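\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate,booktabs,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\mR{{\mathbb R}}
\def\mE{{\mathbb E}}
\def\mP{{\mathbb P}}
\def\mQ{{\mathbb Q}}
\def\mZ{{\mathbb Z}}
\def\mN{{\mathbb N}}
\def\bH{{\mathbf H}}
\def\bE{{\mathbf E}}
\def\sG{{\mathscr G}}
\def\cI{{\mathcal I}}
\def\cH{{\mathcal H}}
\def\PP{{\mathsf P}}
\def\1{{\mathbf 1}}
\def\dif{{\rm d}}
\def\e{{\rm e}}
\def\eps{\varepsilon}
\def\div{\mathop{\rm div}\nolimits}
\def\<{\langle}
\def\>{\rangle}
\def\leq{\leqslant}
\def\geq{\geqslant}
\allowdisplaybreaks

\begin{document}

\title[The superdiffusion exponent in high dimensions]{The superdiffusion exponent for SDEs with divergence-free Gaussian drifts in dimensions five and higher}
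\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H\in(0,1)$, and let $b$ be a stationary, divergence-free Gaussian field on $\mR^d$ with spectral density comparable to $|\xi|^{2-d-2H}$. The stochastic differential equation
$$
\dif X_t=b(X_t)\dif t+\sqrt2\,\dif W_t
$$
has a distributional drift that is supercritical at large scales. Bouchaud and Georges predicted that $\mE|X_t|^2\asymp t^{2/(2-H)}$, which has been proved for small $H$. We prove it for every $H\in(0,1)$ when $d\geq5$, and for $H>1/2$ when $d=4$. The bounds hold for all moments, with no logarithmic loss, and the maximal displacement has exponent $1/(2-H)$ almost surely. We also obtain the predicted lower bound on the mean square maximal displacement for all $d\geq2$ and all $H$. The proof uses no small parameter. It rests on a Krylov estimate in which the randomness of the drift takes over the role of the Brownian motion. As an application, we construct nontrivial solutions of the noiseless equation $\dot X=b(X)$ as vanishing-noise limits.
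\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Fix $d\geq2$ and $H\in(0,1)$, and put $\gamma:=d-2+2H$. We study the stochastic differential equation (SDE)
\begin{align}\label{SDE0}
\dif X_t=b(X_t)\dif t+\sqrt2\,\dif W_t,\qquad X_0=0,
\end{align}
where $W$ is a standard Brownian motion in $\mR^d$ and $b$ is an independent random vector field with the following property.
\begin{itemize}
\item[{\bf (H)}] The field $b$ is centered, stationary and Gaussian. For some $\Theta\geq1$, its matrix-valued spectral density $\Sigma$ satisfies
$$
\Theta^{-1}|\xi|^{-\gamma}\PP(\xi)\leq\Sigma(\xi)\leq\Theta|\xi|^{-\gamma}\PP(\xi),\qquad \PP(\xi):={\mathbb I}-\frac{\xi\otimes\xi}{|\xi|^2}.
$$
\end{itemize}
Such a field is divergence-free, and is a distribution of regularity just below $H-1$. For $\Theta=1$ it is the random environment of Hao and Zhang \cite[Section 6.2]{HZ}. They solve \eqref{SDE0} for almost every $b$, with the drift term understood as a limit of mollified drifts.

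Accordingly, we fix a smooth probability density $\phi$ supported in the unit ball, write $\phi_r:=r^{-d}\phi(\cdot/r)$ and $f_\eps:=f*\phi_\eps$, and let $X$ be the solution of
\begin{align}\label{SDE}
\dif X_t=b_\eps(X_t)\dif t+\sqrt2\,\dif W_t,\qquad X_0=0,\qquad \eps\in(0,1].
\end{align}
All our constants are independent of $\eps$. The results thus cover both the smooth model $\eps=1$ and the limit $\eps\to0$ (see Remark \ref{Re2}).

Our question is how far the particle travels in time $t$. Scaling suggests the answer. The field $b^\lambda(x):=\lambda^{1-H}b(\lambda x)$ again satisfies {\bf (H)}. Formally, $\lambda^{-1}X_{\lambda^2t}$ solves \eqref{SDE0} with drift $\lambda^Hb^\lambda$, so the equation is
$$
\text{\bf subcritical as }\lambda\to0,\qquad \text{\bf supercritical as }\lambda\to\infty.
$$
The rescaling that preserves the size of the drift is $\lambda^{-1}X_{\lambda^{2-H}t}$, and it multiplies the noise by $\lambda^{-H/2}$. If the displacement stays of order one as this noise vanishes, then
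\begin{align}\label{BG}
\mE|X_t|^2\asymp t^{2\nu_H}\quad\text{for }t\geq1,\qquad \nu_H:=\frac1{2-H}.
\end{align}
This is the prediction of Bouchaud and Georges \cite{BG}, which grew out of the renormalization group computations in \cite{BCGL,HK}. The difficulty is that the usual estimates for distributional drifts draw their strength from the noise, and degenerate with it.

The table lists earlier results. For $H\leq0$ the field is mollified at a fixed scale.

\begin{center}
\begin{tabular}{c|c|c}\toprule
Value of $H$ & Predicted $\mE|X_t|^2$ & Status\\ \midrule
$H<0$ & $t$ & proved, see \cite{KLO}\\ \midrule
$H=0$ & $t\sqrt{\log t}$ & proved, see \cite{CHT,CMOW,ABK24}\\ \midrule
$0<H\ll1$ & $t^{2/(2-H)}$ & proved in \cite{ABK26}\\ \midrule
$0<H<1$ & $t^{2/(2-H)}$ & non-matching bounds in \cite{KO}\\ \bottomrule
\end{tabular}
\end{center}

\begin{itemize}
\item For $H<0$ the drift has a stationary stream matrix, and homogenization theory gives diffusive behavior.
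\item For $H=0$, superdiffusivity in the plane was shown in \cite{TV}. The rate was found in \cite{CHT,CMOW}, and a quenched central limit theorem in all dimensions $d\geq2$ is proved in \cite{ABK24}.
\item For $H\in(0,1)$, Komorowski and Olla \cite{KO} proved power-law superdiffusivity, with different exponents in the upper and lower bounds. Variational arguments for the phase diagram are given in \cite{Fa}. Shear flows can be solved exactly \cite{AM}, but have other exponents.
\item Armstrong, Bou-Rabee and Kuusi \cite{ABK26} proved \eqref{BG} in every dimension $d\geq2$ for sufficiently small $H$, by a rigorous renormalization group argument.
\end{itemize}

\subsection{Main results}
The symbols $\mP$ and $\mE$ refer to both $b$ and $W$. We write $\|Z\|_p:=(\mE|Z|^p)^{1/p}$ and
$$
R_t:=\sup_{s\in[0,t]}|X_s|.
$$
Our first result establishes \eqref{BG} under the condition
\begin{align}\label{DIM}
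d>5-2H,
\end{align}
that is, for all $H\in(0,1)$ if $d\geq5$, and for $H>\frac12$ if $d=4$.

\begin{theorem}[High dimensions]\label{Th1}
Assume {\bf (H)} and \eqref{DIM}.
\begin{enumerate}[(i)]
\item For every $p>0$ there is a constant $C$ such that for all $t\geq1$,
$$
C^{-1}t^{\nu_H}\leq\|X_t\|_p\leq\|R_t\|_p\leq Ct^{\nu_H}.
$$
\item Let $Z_t$ be either $R_t$ or its quenched root mean square $(\mE[R_t^2\,|\,b])^{1/2}$. For every $n\in\mN$ there is a constant $C$ such that for all $t\geq1$ and $A\in[1,t^{\nu_H}]$,
$$
\mP\big(A^{-1}t^{\nu_H}\leq Z_t\leq At^{\nu_H}\big)\geq1-CA^{-n}.
$$
Moreover, $\log Z_t/\log t\to\nu_H$ almost surely as $t\to\infty$.
\end{enumerate}
\end{theorem}

Without \eqref{DIM} we have the following bounds.

\begin{theorem}[General dimensions]\label{Th2}
Assume {\bf (H)}.
\begin{enumerate}[(i)]
\item Let $d\geq2$ and $p>2-H$. There is a constant $c>0$ such that
$$
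\|R_t\|_p\geq ct^{\nu_H}\ \text{ for all }t\geq1,\qquad \limsup_{t\to\infty}t^{-\nu_H}\|X_t\|_2\geq c.
$$
\item Let $d\geq3$ and $p>0$, and let $\nu\in[\nu_H,1)$ satisfy $\nu>\frac12+\frac H{d-1}$. There is a constant $C$ such that $\|R_t\|_p\leq Ct^\nu$ for all $t\geq1$.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
Condition \eqref{DIM} says exactly that $\nu=\nu_H$ is allowed in (ii). For $d=4$ and $H\leq\frac12$, the exponents $\nu_H$ and $\frac12+\frac H3$ differ by less than $0.012$, and they agree at $H=\frac12$. We do not obtain the matching upper bound for $d=2,3$, or for $d=4$ and $H<\frac12$.
\end{remark}

\begin{remark}\label{Re2}\rm
By Corollary \ref{Co} below, the laws of $(b,X)$ are tight as $\eps\to0$, and all moments of $R_t$ stay bounded. The annealed moment and tail bounds therefore pass to every limit point. The remaining assertions of Theorems \ref{Th1} and \ref{Th2} are deduced from these bounds and from the stationarity of the increments, so they also hold for every limit point.
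\end{remark}

As an application we let the noise vanish. For $\kappa\in(0,1]$ and $0<\eps\leq\kappa^{1/H}$, let $X^{\kappa,\eps}$ solve
\begin{align}\label{SDEk}
\dif X^{\kappa,\eps}_t=b_\eps(X^{\kappa,\eps}_t)\dif t+\sqrt{2\kappa}\,\dif W_t,\qquad X^{\kappa,\eps}_0=0.
\end{align}

\begin{theorem}[Vanishing noise]\label{Th3}
Assume {\bf (H)} and \eqref{DIM}.
\begin{enumerate}[(i)]
\item There is $\delta=\delta(d,H)\in(0,1)$ such that for all $p\geq1$, $t>0$ and $r\in(0,t^{\nu_H}]$,
\begin{align}\label{Kry0}
\left\|\int_0^t(b_\eps-b_\eps*\phi_r)(X^{\kappa,\eps}_s)\dif s\right\|_p\leq Cr^\delta t^{\nu_H(1-\delta)},
\end{align}
where $C$ does not depend on $\kappa,\eps,t,r$.
\item The laws of $(b,X^{\kappa,\eps},W)$ are tight. Every limit point $(b,X,W)$ as $\eps\to0$ and $\kappa\to\kappa_0\in[0,1]$ satisfies
$$
X_t=\lim_{r\to0}\int_0^t(b*\phi_r)(X_s)\dif s+\sqrt{2\kappa_0}\,W_t,\qquad t>0,
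$$
with convergence in every $L^p(\mP)$, $p<\infty$. If $\kappa_0=0$, then $\|X_t\|_p\asymp t^{\nu_H}$ for all $t>0$.
\end{enumerate}
\end{theorem}

Thus the equation $\dot X=b(X)$ has nontrivial solutions, with the drift term defined by mollification as in \cite{HZ}, although $b$ is not a function.

The proofs combine three steps.
\begin{itemize}
\item We write $b=b'+b''$ with independent, identically distributed summands, and treat $b''$ as a noise. For a vector field $g$ built from $b'$, the integral $\int_0^t\div g_\eps(X_s)\dif s$ is the sum of a forward and a backward martingale. We condition both on $b'$ and the whole path. This leaves the sum unchanged, but replaces the quadratic variation by a much smaller Fisher information (Proposition \ref{Pr1}).
\item The Fisher information measures the cost of imitating $g$ along the path by a divergence-free field. The obstruction is that the path may nearly seal off a region in which $g$ has a source. We bound the cost by the covering numbers of the path (Theorem \ref{ThA}). This is where the dimension enters.
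\item Moment bounds for $X$ control these covering numbers. For the best constant $\Lambda$ in the moment bound, this leads to $\Lambda\leq C\Lambda^{1-\delta}$.
\end{itemize}

\subsection{Comparison with related works}

{\bf Renormalization group method.}
The work \cite{ABK26} shows that the coarse-grained generator stays close to a multiple of the Laplacian at every scale, which requires $H$ to be small. In that range it gives more than we do. It covers $d=2,3$ and non-Gaussian fields, estimates the prefactor and the quenched variance at a fixed time, and proves regularity estimates. Our argument has no such approximation and no restriction on $H$ when $d\geq5$, but it depends on the field being Gaussian.

{\bf Krylov estimates and the It\^o trick.}
The Krylov estimates in \cite{HZ} come from the Kolmogorov equation. Those in \cite{GP} come from the forward-backward decomposition of Lyons and Zheng \cite{LZ}, known as the It\^o trick. For \eqref{SDEk}, the It\^o trick bounds the left side of \eqref{Kry0} by $Cr^H\sqrt{t/\kappa}$. For \eqref{SDE} it gives only $\mE|X_t|^2\leq Ct^{1+H}$. We start from the same decomposition, and the conditioning is what removes the dependence on $\kappa$.

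{\bf Other ingredients.}
Stationarity of the environment seen from the particle goes back to \cite{PS}. That a Gaussian drift remains Gaussian given the path is a basic fact of filtering theory \cite{LS}. Our lower bound is a Cram\'er--Rao inequality, close in spirit to the changes of measure used for the KPZ equation in \cite{BQS}. The proof of Lemma \ref{Poi} adapts the standard proof of the boxing inequality \cite{Gu}.

\subsection{Organization of the paper}
Section 2 collects elementary facts on stationary fields. Section 3 is deterministic and treats vector fields supported near a thin set. Section 4 contains the conditioned It\^o trick. Theorems \ref{Th2}, \ref{Th1} and \ref{Th3} are proved in Sections 5, 6 and 7, in this order.

Constants may depend on $d,H,\Theta,\phi$ and the exponents in use, but never on $\eps$, on time or on a length scale. We write $A\lesssim B$ for $A\leq CB$, and $A\asymp B$ if also $B\lesssim A$. The closed $r$-neighborhood of a set $\Gamma$ is $\Gamma^r$. A dyadic number is an element of $\{1,2,4,\dots\}$.

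\section{Preliminaries}

\subsection{Sobolev norms and Gaussian fields}
Put $\|f\|_{\dot\bH^s}:=\||\xi|^s\hat f\|_{L^2}$ and
$$
m:=\tfrac\gamma2=\tfrac d2-1+H\in(0,\tfrac d2).
$$
Let $h$ be smooth and vanish outside a set of volume $V$. Interpolation between $L^2$ and $\dot\bH^d$ gives, for every $r>0$,
\begin{align}\label{Int}
\|h\|_{\dot\bH^m}\lesssim V^{1/2}r^{-m}\max_{0\leq j\leq d}r^j\|\nabla^jh\|_{L^\infty}.
\end{align}
We also write $\PP$ for the Leray projection, whose symbol is $\PP(\xi)$.

From now on we realize the drift as
$$
b=b'+b'',
$$
where $b',b''$ are centered Gaussian fields with spectral density $\Sigma/2$, and $b',b'',W$ are independent. Exchanging $b'$ and $b''$ does not change $X$, so any estimate for $(b',X)$ also holds for $(b'',X)$. By {\bf (H)},
\begin{align}\label{Low}
\mE\<b'',\mu\>^2\geq(2\Theta)^{-1}\|\PP\mu\|^2_{\dot\bH^{-m}},\qquad\mu\in C_c^\infty(\mR^d;\mR^d).
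\end{align}
For a Fourier multiplier $\mathsf a(D)$ and any $p<\infty$, {\bf (H)} also gives
\begin{align}\label{Up}
\|(\mathsf a(D)b')(0)\|_p^2\lesssim\int_{\mR^d}|\mathsf a(\xi)|^2|\xi|^{-\gamma}\dif\xi.
\end{align}

\begin{definition}
A random vector field $g:\mR^d\to\mR^d$ is admissible if $(b',g)$ is jointly stationary and independent of $(b'',W)$, and $g(0)$ has finite moments of all orders.
\end{definition}

For a smooth stationary field $g$ and $\ell>0$, set
$$
[g]_{\ell,q}:=\max_{0\leq j\leq d+2}\ell^j\|\nabla^jg(0)\|_q.
$$

\begin{lemma}\label{Sup}
For $\delta\in(0,1)$ and $q>d/\delta$, the random variable
$$
\Xi:=\sup_{x\in\mR^d}(1+|x|/\ell)^{-\delta}\max_{0\leq j\leq d+1}\ell^j|\nabla^jg(x)|
$$
satisfies $\|\Xi\|_q\lesssim[g]_{\ell,q}$.
\end{lemma}
\begin{proof}
By scaling take $\ell=1$. Applying the embedding $W^{1,q}\subset L^\infty$ on each unit cube, we get $\mE\,\Xi^q\lesssim\sum_{k\in\mZ^d}(1+|k|)^{-\delta q}[g]_{1,q}^q$.
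\end{proof}

In particular $b_\eps$ grows sublinearly, so \eqref{SDE} has a unique global solution. We also need a simple self-normalized moment bound (compare \cite{DKL}).

\begin{lemma}\label{Self}
Suppose that $I\geq0$ and $\mE\,\e^{\alpha F-2\alpha^2I}\leq1$ for all $\alpha\in\mR$. Then $\|F\|_p\lesssim\|I^{1/2}\|_{p'}$ whenever $1\leq p<p'$.
\end{lemma}
\begin{proof}
By homogeneity it suffices to bound $\|F\|_p$ when $\|I^{1/2}\|_{p'}\leq1$. Taking $\alpha=\pm x/(4y^2)$ gives
$$
\mP(|F|>x)\leq\mP(|F|>x,\ I\leq y^2)+\mP(I>y^2)\leq2\e^{-x^2/(8y^2)}+y^{-p'}.
$$
Now choose $y=x^\theta$ with $p/p'<\theta<1$.
\end{proof}

\subsection{Stationarity and time reversal}
Given an admissible $g$, write $\omega:=(b',g,b'')$ and $\tau_x\omega:=\omega(x+\cdot)$.

\begin{lemma}\label{Rev}
Let $v\in\mR^d$, and let $X^\pm$ solve \eqref{SDE} with the drift replaced by $\pm(b_\eps+v)$. For every $t>0$,
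$$
\big(\tau_{X^+_t}\omega,\ (X^+_{t-s}-X^+_t)_{s\leq t}\big)\ \text{ has the law of }\ \big(\omega,\ (X^-_s)_{s\leq t}\big).
$$
In particular, $\tau_{X_t^+}\omega$ has the law of $\omega$, and $X^+$ has stationary increments.
\end{lemma}
\begin{proof}
For fixed $\omega$, let $\bE^\pm_x$ be the expectation over the path $w$ of $X^\pm$ started at $x$, and put $\check w_s:=w_{t-s}$. The drift is divergence-free, so the two diffusions are dual with respect to Lebesgue measure. Hence $w\mapsto\check w$ maps $\int\dif x\,\bE^+_x$ to $\int\dif x\,\bE^-_x$.

Let $\Psi\geq0$ satisfy $\Psi(\tau_x\omega,w-x)=\Psi(\omega,w)$ for all $x$, and let $f$ be a probability density. Using stationarity, duality and stationarity again,
\begin{align*}
\mE\bE_0^+\Psi(\omega,\check w)&=\mE\int\bE^+_x[f(w_0)\Psi(\omega,\check w)]\dif x=\mE\int\bE^-_x[f(w_t)\Psi(\omega,w)]\dif x\\
&=\int\mE\bE_0^-[f(x+w_t)\Psi(\omega,w)]\dif x=\mE\bE_0^-\Psi(\omega,w).
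\end{align*}
This proves the equality in law. The increments are stationary by the Markov property for fixed $\omega$.
\end{proof}

\section{A study of vector fields supported near a thin set}

In this section we show that a vector field $\mu$ supported near a thin set is controlled by its divergence-free part $\PP\mu$, up to a small multiple of $\|\mu\|_{L^1}$. Some thinness is necessary, because the gradient of the indicator of a ball lives on a sphere and is annihilated by $\PP$.

We fix $d\geq3$ and $z\in(1,2)$ such that
\begin{align}\label{Beta}
\beta:=z\Big(\frac12+\frac H{d-1}\Big)<1.
\end{align}
We also fix numbers $1\leq\ell\leq Y$ and a nonempty compact set $\Gamma$ with the following property.
\begin{itemize}
\item[{\bf (C)}] For every $r\in[1,Y]$, the set $\Gamma$ is covered by at most $2N(r)$ closed balls of radius $r$, where $N(r):=(Y/r)^z$.
\end{itemize}
Define
$$
\lambda(r):=rN(r)^{1/(d-1)},\qquad\varrho(x):=\max\{1,{\rm dist}(x,\Gamma)\}.
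$$
The function $\lambda$ is increasing, $\lambda(6r)\leq6\lambda(r)$, and $\lambda(Y)=Y$. One may think of $\lambda(r)$ as the size of the largest cavity that $\Gamma^r$ could enclose.

\subsection{A weighted Poincar\'e inequality}

\begin{lemma}\label{Poi}
For every open cube $Q$ of side $2\ell$ and every $v\in C^\infty(\mR^d)$,
$$
\inf_{c\in\mR}\int_Q|v-c|\,\dif x\lesssim\ell^{1-H}\int_Q\lambda(\varrho)^H|\nabla v|\,\dif x.
$$
\end{lemma}
\begin{proof}
Take for $c$ a median of $v$ on $Q$. By the coarea formula applied to $\pm v$, it suffices to prove that
\begin{align}\label{Iso}
|E|\lesssim\ell^{1-H}\int_{Q\cap\{v=\tau\}}\lambda(\varrho)^H\dif\cH^{d-1}
\end{align}
whenever $E:=Q\cap\{v>\tau\}$ satisfies $|E|\leq|Q|/2$.

Consider the maximal open dyadic subcubes $Q'$ of $Q$ in which $E$ has density greater than $2^{-d-1}$. They are disjoint and cover $E$ up to a null set. In each of them the density of $E$ is at most $\frac12$, by maximality if $Q'\neq Q$ and by assumption if $Q'=Q$.

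Fix such a cube $Q'$, of side $h\leq2\ell$. Under the uniform measure on $Q'$, the variance of $\1_E$ is at least $2^{-d-2}$. By the Efron--Stein inequality, there is an edge direction of $Q'$ such that a fraction at least $c_0:=2^{-d}/d$ of the segments crossing $Q'$ in this direction meet both $E$ and its complement. Each of these segments meets $\{v=\tau\}$. If $\pi$ is the projection along this direction, we conclude that
$$
\cH^{d-1}\big(\pi(Q'\cap\{v=\tau\})\big)\geq c_0h^{d-1}.
$$

Choose $c_1\in(0,\frac12)$ with $2(4c_1)^{d-1}\leq c_0/2$, and let $D:=\{\lambda(\varrho)<c_1h\}$. If $D$ is nonempty, then $\lambda(1)<c_1h<\lambda(Y)$. Hence $\lambda(r)=c_1h$ for some $r\in(1,Y)$, and $D\subset\Gamma^r$. By {\bf (C)},
$$
\cH^{d-1}(\pi(D))\leq2N(r)(4r)^{d-1}=2(4c_1h)^{d-1}\leq c_0h^{d-1}/2.
$$
Therefore $(Q'\cap\{v=\tau\})\setminus D$ has $\cH^{d-1}$-measure at least $c_0h^{d-1}/2$. On this set, $\ell^{1-H}\lambda(\varrho)^H\gtrsim h$. It follows that
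$$
|E\cap Q'|\leq h^d\lesssim\ell^{1-H}\int_{Q'\cap\{v=\tau\}}\lambda(\varrho)^H\dif\cH^{d-1}.
$$
Summing over $Q'$ proves \eqref{Iso}.
\end{proof}

\subsection{Control by the divergence-free part}

\begin{theorem}\label{ThA}
Assume \eqref{Beta} and {\bf (C)}. Let $g$ be a smooth vector field with $\ell^j|\nabla^jg|\leq1$ on $\Gamma^{2d\ell}$ for $0\leq j\leq d+1$. For every smooth vector field $\mu$ supported in $\Gamma^1$,
$$
|\<g,\mu\>|\lesssim\ell^{1-H}(Y/\ell)^\beta\Big(\|\PP\mu\|_{\dot\bH^{-m}}+Y^{-z/2}\|\mu\|_{L^1}\Big).
$$
\end{theorem}
\begin{proof}
Write $\mu=\sigma+\nabla u$, where $\sigma:=\PP\mu$ and $u:=\Delta^{-1}\div\mu$ are smooth. By homogeneity we may assume
$$
\|\sigma\|_{\dot\bH^{-m}}\leq1,\qquad\|\mu\|_{L^1}\leq Y^{z/2}.
$$
The idea is that $\nabla u=-\sigma$ outside $\Gamma^1$, and that by Lemma \ref{Poi} the gradient near $\Gamma$ has little effect on $u$.

For $1\leq r\leq d\ell$, property {\bf (C)} gives $|\Gamma^{6r}|\lesssim r^dN(r)$. Hence
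\begin{align}\label{Vol}
|\Gamma^{6r}|^{1/2}r^{-m}\lesssim a_r:=r^{1-H}N(r)^{1/2}.
\end{align}
Note that $\|\mu\|_{L^1}\leq a_1$. Since $\lambda(r)^Ha_r=r(Y/r)^\beta$ and $\beta<1$, summation over dyadic $r$ gives
\begin{align}\label{Sum}
\mathcal S:=\sum_{r\leq d\ell}\Big(\frac{\lambda(r)}\ell\Big)^Ha_r\asymp\ell^{1-H}(Y/\ell)^\beta.
\end{align}
We shall show that $|\<g,\mu\>|\lesssim\mathcal S$.

{\bf (Step 1).} We mollify $u$ at a scale comparable to the distance from $\Gamma$. For dyadic $r$, choose a smooth $\chi_r:\mR^d\to[0,1]$ that equals $1$ on $\Gamma^{4r}$, vanishes outside $\Gamma^{6r}$, and satisfies $|\nabla^j\chi_r|\lesssim r^{-j}$. Put $\theta_1:=\chi_1$, and $\theta_r:=\chi_r-\chi_{r/2}$ for $r\geq2$. These functions form a locally finite partition of unity, and $\theta_r=0$ on $\Gamma^{2r}$ for $r\geq2$. Define
$$
v:=\sum_r\theta_r\,(u*\phi_r).
$$
The vector field $\psi(x):=\int_1^2s^{-1}x\phi_s(x)\dif s$ is smooth, is supported in the ball of radius $2$, and satisfies $\div\psi=\phi_1-\phi_2$. With $\psi_r:=r^{-d}\psi(\cdot/r)$ we get $u*\phi_r-u*\phi_{2r}=r\,\psi_r*\nabla u$, where the convolution includes the scalar product. Thus
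\begin{align*}
\nabla v&=\sum_r\theta_r\,(\phi_r*\nabla u)+\sum_rr\nabla\chi_r\,(\psi_r*\nabla u)\\
&=\theta_1(\phi_1*\mu)-\sum_r\Big(\theta_r\,(\phi_r*\sigma)+r\nabla\chi_r\,(\psi_r*\sigma)\Big).
\end{align*}
The second equality holds because, apart from $\theta_1(\phi_1*\nabla u)$, no term involves values of $\nabla u$ on $\Gamma^1$.

By Plancherel's theorem, $\|\phi_r*\sigma\|_{L^2}+\|\psi_r*\sigma\|_{L^2}\lesssim r^{-m}$. The $r$-th summand is supported in $\Gamma^{6r}$, where $\lambda(\varrho)\leq6\lambda(r)$. It vanishes on $\Gamma^{2d\ell}$ if $r>d\ell$. By the Cauchy--Schwarz inequality and \eqref{Vol},
\begin{align}\label{Grad}
\ell^{-H}\int_{\Gamma^{2d\ell}}\lambda(\varrho)^H|\nabla v|\,\dif x\lesssim\Big(\frac{\lambda(1)}\ell\Big)^H\|\mu\|_{L^1}+\mathcal S\lesssim\mathcal S.
\end{align}

{\bf (Step 2).} We localize $g$. Let $(\varphi_Q)$ be a smooth partition of unity subordinate to the cubes $Q=\ell k+(-\ell,\ell)^d$, $k\in\mZ^d$, with $|\nabla^j\varphi_Q|\lesssim\ell^{-j}$. Let $\mathcal Q$ be the family of those cubes that meet $\Gamma^1$. They have bounded overlap and lie in $\Gamma^{2d\ell}$. Put
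$$
G:=\sum_{Q\in\mathcal Q}\varphi_Qg,\qquad f:=\div G.
$$
Then $G=g$ on the support of $\mu$, and $|\nabla^jG|\lesssim\ell^{-j}$ for $j\leq d+1$. Integrating by parts,
\begin{align}\label{Dec}
\<g,\mu\>=\<G,\sigma\>-\<f,u-v\>-\<f,v\>.
\end{align}

{\bf (Step 3).} We estimate the three terms in \eqref{Dec}. By \eqref{Int}, \eqref{Sum} and $z/2\leq\beta$,
$$
|\<G,\sigma\>|\leq\|G\|_{\dot\bH^m}\lesssim\ell^{1-H}(Y/\ell)^{z/2}\lesssim\mathcal S.
$$

For the second term, write $\<f,u-v\>=\sum_{r\leq d\ell}\<f\theta_r,u-u*\phi_r\>$ and
$$
(u-u*\phi_r)(x)=r\int_0^1\!\!\int_{\mR^d}\phi(y)\,y\cdot(\mu-\sigma)(x-sry)\,\dif y\,\dif s.
$$
On the support of $\theta_r$, the field $\mu$ contributes only when $r=1$. Using the translation invariance of the norm of $\dot\bH^{-m}$, then \eqref{Int} and \eqref{Vol}, we find
$$
|\<f,u-v\>|\lesssim\ell^{-1}\|\mu\|_{L^1}+\sum_{r\leq d\ell}r\|f\theta_r\|_{\dot\bH^m}\lesssim\sum_{r\leq d\ell}\frac r\ell\,a_r\lesssim\mathcal S.
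$$
In the last step we used that $r/\ell\lesssim(r/\ell)^H\lesssim(\lambda(r)/\ell)^H$ for $r\leq d\ell$.

Finally, each $\div(\varphi_Qg)$ has integral zero and is bounded by $C/\ell$. By Lemma \ref{Poi} and \eqref{Grad},
$$
|\<f,v\>|\lesssim\ell^{-1}\sum_{Q\in\mathcal Q}\inf_c\int_Q|v-c|\,\dif x\lesssim\ell^{-H}\int_{\Gamma^{2d\ell}}\lambda(\varrho)^H|\nabla v|\,\dif x\lesssim\mathcal S.
$$
Together with \eqref{Sum}, these bounds prove the theorem.
\end{proof}

\section{The It\^o trick conditioned on the path}

In this section $d\geq2$. Fix $t>0$ and an admissible field $g$. Let $\sG$ be the $\sigma$-field generated by $b'$, $g$ and $(X_s)_{s\leq t}$. On $\mathbb H:=L^2([0,t];\mR^d)$, let $K$ be the nonnegative operator
$$
(K\zeta)_s:=\int_0^t\mathsf C(X_s-X_{s'})\zeta_{s'}\dif s',\qquad\mathsf C(x-y):=\mE[b''_\eps(x)\otimes b''_\eps(y)].
$$
With $\mathbf g:=(g_\eps(X_s))_{s\leq t}\in\mathbb H$, define
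$$
\cI(g):=\<\mathbf g,(2+K)^{-1}\mathbf g\>_{\mathbb H},\qquad M:=\frac1{\sqrt2}\int_0^tg_\eps(X_s)\cdot\dif W_s,\qquad S:=\mE[M\,|\,\sG].
$$
The quadratic variation of $M$ is $\frac12|\mathbf g|_{\mathbb H}^2$, which is the value of $\cI(g)$ for $K=0$.

\begin{proposition}\label{Pr1}
For every $\alpha\in\mR$,
\begin{align}\label{E1}
\mE\exp\Big(\alpha S-\frac{\alpha^2}2\cI(g)\Big)\leq1
\end{align}
and
\begin{align}\label{E2}
\mE\exp\Big(\alpha\int_0^t\div g_\eps(X_s)\dif s-2\alpha^2\cI(g)\Big)\leq1.
\end{align}
\end{proposition}
\begin{proof}
{\bf (Step 1).} We identify the conditional law of $B:=(b''_\eps(X_s))_{s\leq t}\in\mathbb H$. Let $\mQ$ be the law under which $\omega$ has its original distribution and $X/\sqrt2$ is an independent Brownian motion. By Girsanov's theorem, the law of $(\omega,X)$ under $\mP$ has the $\mQ$-density
$$
\exp\Big(\frac12\int_0^tb_\eps(X_s)\cdot\dif X_s-\frac14\int_0^t|b_\eps(X_s)|^2\dif s\Big).
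$$
Up to a $\sG$-measurable factor, this equals
\begin{align}\label{Tilt}
\exp\Big(\frac12J-\frac14|B|_{\mathbb H}^2\Big),\qquad J:=\int_0^tb''_\eps(X_s)\cdot\big(\dif X_s-b'_\eps(X_s)\dif s\big).
\end{align}
Under $\mQ$ the field $b''$ is independent of $\sG$, and $J$ is an almost sure limit of a sequence of Riemann sums, which are linear in $b''$. So under $\mQ(\cdot\,|\,\sG)$ the pair $(B,J)$ is centered Gaussian, and $B$ has covariance $K$.

In an eigenbasis of $K$, the coordinates $B_n$ are independent, with variances $k_n$. We can write $J=\sum_nc_nB_n+J'$, with $J'$ independent of $B$. The weight \eqref{Tilt} then factorizes. It shifts the mean of each $B_n$ and changes its variance to $k_n/(1+k_n/2)$. By Bayes' formula, under $\mP(\cdot\,|\,\sG)$ the vector $B$ is Gaussian with covariance $2K(2+K)^{-1}$.

{\bf (Step 2).} By \eqref{SDE},
\begin{align}\label{Mart}
M=\frac12\int_0^tg_\eps(X_s)\cdot\dif X_s-\frac12\int_0^t(g_\eps\cdot b_\eps)(X_s)\dif s.
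\end{align}
Hence $M+\frac12\<\mathbf g,B\>_{\mathbb H}$ is $\sG$-measurable. Given $\sG$, the variable $M$ is therefore Gaussian, with mean $S$ and variance
$$
\tfrac12\<\mathbf g,K(2+K)^{-1}\mathbf g\>_{\mathbb H}=\tfrac12|\mathbf g|_{\mathbb H}^2-\cI(g).
$$
Consequently,
$$
\mE\Big[\e^{\alpha M-\alpha^2|\mathbf g|_{\mathbb H}^2/4}\,\Big|\,\sG\Big]=\e^{\alpha S-\alpha^2\cI(g)/2}.
$$
The stochastic exponential on the left has expectation at most one. This proves \eqref{E1}.

{\bf (Step 3).} Put $\hat\omega:=\tau_{X_t}\omega$ and $\hat X_s:=X_{t-s}-X_t$. By Lemma \ref{Rev}, this pair has the law of the system with drift $-b_\eps$, to which Steps 1 and 2 apply as well. Denote its associated objects by $\hat\sG,\hat M,\hat S,\hat\cI(g)$.

Since $X_t=-\hat X_t$, we have $\hat\sG=\sG$. The kernel of $K$ depends only on differences of positions, so $\hat\cI(g)=\cI(g)$.

Let $F:=\int_0^t\div g_\eps(X_s)\dif s$. In Stratonovich form, \eqref{Mart} reads
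$$
2M=\int_0^tg_\eps(X_s)\circ\dif X_s-F-\int_0^t(g_\eps\cdot b_\eps)(X_s)\dif s.
$$
In the formula for $2\hat M$, the first and third terms change sign and the second does not. Thus $-F=M+\hat M$. As $F$ is $\sG$-measurable, conditioning gives
$$
-F=S+\hat S.
$$
Now \eqref{E2} follows from the Cauchy--Schwarz inequality and \eqref{E1}, applied to $S$ and $\hat S$ with parameter $-2\alpha$.
\end{proof}

The next lemma links $\cI(g)$ to Section 3.

\begin{lemma}\label{Dual}
Let $\Gamma:=\{X_s:s\leq t\}$. Then $\cI(g)^{1/2}\lesssim\sup_\mu|\<g,\mu\>|$, where $\mu$ ranges over the smooth vector fields supported in $\Gamma^1$ with
$$
\|\PP\mu\|_{\dot\bH^{-m}}\leq1,\qquad\|\mu\|_{L^1}\leq\sqrt t.
$$
\end{lemma}
\begin{proof}
We have $\cI(g)^{1/2}=\sup\{\<\mathbf g,\zeta\>_{\mathbb H}:\<\zeta,(2+K)\zeta\>_{\mathbb H}\leq1\}$. Given such a $\zeta$, the field
$$
\mu(x):=\int_0^t\zeta_s\phi_\eps(X_s-x)\dif s
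$$
is smooth and supported in $\Gamma^1$. It satisfies $\<\mathbf g,\zeta\>_{\mathbb H}=\<g,\mu\>$ and $\|\mu\|_{L^1}\leq\sqrt t$. By \eqref{Low}, applied with the path held fixed, $\|\PP\mu\|^2_{\dot\bH^{-m}}\leq2\Theta\<\zeta,K\zeta\>_{\mathbb H}\leq2\Theta$.
\end{proof}

Discarding $K$ recovers the classical estimates, which we use at small scales.

\begin{corollary}\label{Co}
For $p\geq1$ and $t>0$,
\begin{align}\label{Ito}
\left\|\int_0^t\div g_\eps(X_s)\dif s\right\|_p\lesssim\sqrt t\,\|g(0)\|_{2p}
\end{align}
and
\begin{align}\label{Short}
\|R_t\|_p\lesssim\sqrt t+t.
\end{align}
\end{corollary}
\begin{proof}
Since $\cI(g)\leq\frac12|\mathbf g|_{\mathbb H}^2$, Lemma \ref{Rev} gives $\|\cI(g)^{1/2}\|_{2p}\leq\sqrt t\,\|g(0)\|_{2p}$. So \eqref{Ito} follows from \eqref{E2} and Lemma \ref{Self}.

Let $f$ be a component of $b'$. Write
\begin{align}\label{Hi}
f=\div g^{\rm hi}+\1_{\{|D|\leq1\}}f,\qquad g^{\rm hi}:=\nabla\Delta^{-1}\1_{\{|D|>1\}}f.
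\end{align}
By \eqref{Up} and $d-2<\gamma<d$, both $g^{\rm hi}(0)$ and $(\1_{\{|D|\leq1\}}f)(0)$ have finite moments. By \eqref{Ito}, Lemma \ref{Rev} and the symmetry between $b'$ and $b''$, we obtain $\|X_t\|_p\lesssim\sqrt t+t$.

By dyadic chaining and the stationarity of the increments,
\begin{align}\label{Chain}
\|R_t\|_p\leq\sum_{k\geq0}2^{k/p}\|X_{2^{-k}t}\|_p.
\end{align}
This gives \eqref{Short} for $p>2$, and hence for all $p$.
\end{proof}

\section{General dimensions: Proof of Theorem \ref{Th2}}

\subsection{Lower bound}

\begin{lemma}\label{CR}
Let $d\geq2$ and $p>2-H$. For all $t\geq1$,
$$
t\lesssim\|X_t\|_p\,\|R_t\|_p^{1-H}.
$$
\end{lemma}
\begin{proof}
Take $g\equiv e_1$, so that $M=W^1_t/\sqrt2$. If we add the constant $\alpha e_1$ to the drift, then the mean displacement at time $t$ is exactly $\alpha te_1$, by Lemma \ref{Rev}. By Girsanov's theorem, this means that $\mE[X_t^1\e^{\alpha M-\alpha^2t/4}]=\alpha t$. Differentiating at $\alpha=0$,
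\begin{align}\label{Resp}
t=\mE[X^1_tM]=\mE[X^1_tS].
\end{align}
The first equality and H\"older's inequality show that $\|R_t\|_p\gtrsim\sqrt t\geq1$.

Choose $\vartheta\in C_c^\infty(\mR^d)$ equal to $x_2$ near the closed unit ball, and let $h:=(\partial_2\vartheta,-\partial_1\vartheta,0,\dots,0)$. The field $\tilde h:=h(\cdot/(1+R_t))$ is divergence-free and equals $e_1$ on $\Gamma^1$. For $\mu$ as in Lemma \ref{Dual},
$$
|\<e_1,\mu\>|=|\<\tilde h,\PP\mu\>|\leq\|\tilde h\|_{\dot\bH^m}\lesssim(1+R_t)^{1-H}.
$$
Thus $\cI(e_1)^{1/2}\lesssim(1+R_t)^{1-H}$. The condition $p>2-H$ means that $p/(p-1)<p/(1-H)$. By \eqref{E1} and Lemma \ref{Self},
$$
\|S\|_{p/(p-1)}\lesssim\|1+R_t\|_p^{1-H}\lesssim\|R_t\|_p^{1-H}.
$$
It remains to apply H\"older's inequality in \eqref{Resp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}(i)]
The first claim follows from Lemma \ref{CR} and $|X_t|\leq R_t$.

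Suppose that $\|X_s\|_2\leq\eta s^{\nu_H}$ for all $s\geq s_0\geq1$. For $t=2^ns_0$, chaining down to the time step $s_0$ gives
$$
\|R_t\|_2\leq\sum_{k=0}^n2^{k/2}\eta(2^{-k}t)^{\nu_H}+2^{n/2}\|R_{s_0}\|_2\leq C\eta t^{\nu_H}+\sqrt t\,\|R_{s_0}\|_2,
$$
because $\nu_H>\frac12$. Letting $n\to\infty$ and using the first claim with $p=2$, we find $\eta\geq c$.
\end{proof}

\subsection{Krylov's estimate and upper bound}
Let $d\geq3$ and let $\nu$ be as in Theorem \ref{Th2}(ii). We can fix $z\in(1/\nu,2)$ satisfying \eqref{Beta}. Put
$$
\delta:=(1-\beta)/2.
$$
It suffices to treat $p$ so large that $\frac1z+\frac1p<\nu$. In particular, $p>2$. Fix $q>\max\{d,p\}/\delta$ and a terminal time $T\geq1$, and define
$$
\Lambda:=1+\sup_{t\in[1,T]}t^{-\nu}\|X_t\|_p.
$$
This is finite by \eqref{Short}. Our aim is to bound it independently of $T$.

\begin{lemma}\label{Cov}
For each $t\in[1,T]$ there is a random variable $Y\geq\max\{t^\nu,R_t\}$ with $\|Y\|_p\lesssim\Lambda t^\nu$ such that $\Gamma=\{X_s:s\leq t\}$ satisfies {\bf (C)}.
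\end{lemma}
\begin{proof}
For $s\in[1,T]$, we use the definition of $\Lambda$ for the terms in \eqref{Chain} with $2^{-k}s\geq1$, and \eqref{Short} for the others. This gives $\|R_s\|_p\lesssim\Lambda s^\nu+s^{1/p}\lesssim\Lambda s^\nu$. For $s\leq1$, \eqref{Short} gives $\|R_s\1_{\{R_s>1\}}\|_p\leq\|R_s\|_{2p}^2\lesssim s$. Hence
\begin{align}\label{Trunc}
\|R_s\1_{\{R_s>1\}}\|_p\lesssim\Lambda s^\nu,\qquad s\in(0,T].
\end{align}
For $k\geq0$ and $0\leq i<2^k$, set
$$
R_{k,i}:=\sup_{s\leq2^{-k}t}|X_{i2^{-k}t+s}-X_{i2^{-k}t}|,\qquad D_k:=\max_iR_{k,i}\1_{\{R_{k,i}>1\}},
$$
and define $Y:=t^\nu+\sum_{k\geq0}2^{k/z}D_k$. By \eqref{Trunc} and the stationarity of the increments,
$$
\|Y\|_p\lesssim\Lambda t^\nu\sum_{k\geq0}2^{k(1/z+1/p-\nu)}\lesssim\Lambda t^\nu.
$$
Clearly $R_t\leq\max\{1,D_0\}\leq Y$. Given $r\in[1,Y]$, choose $k\geq0$ with $N(r)\leq2^k\leq2N(r)$. Then $\Gamma$ is covered by $2^k$ balls of radius $\max\{1,D_k\}\leq\max\{1,2^{-k/z}Y\}\leq r$.
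\end{proof}

We can now prove the main estimate of the paper.

\begin{proposition}[Krylov's estimate]\label{Pr2}
Let $t\in[1,T]$ and $1\leq\ell\leq t^\nu$. For every smooth admissible field $g$,
\begin{align}\label{Kry}
\left\|\int_0^t\div g_\eps(X_s)\dif s\right\|_p\lesssim[g]_{\ell,q}\,\ell^{1-H}\Big(\frac{\Lambda t^\nu}\ell\Big)^{1-\delta}.
\end{align}
\end{proposition}
\begin{proof}
Let $Y$ and $\Xi$ be as in Lemmas \ref{Cov} and \ref{Sup}. The set $\Gamma^{2d\ell}$ lies in the ball of radius $(1+2d)Y$ around the origin. On this set,
$$
\ell^j|\nabla^jg|\lesssim\Xi\,(Y/\ell)^\delta,\qquad j\leq d+1.
$$
Moreover, $\sqrt t\leq Y^{z/2}$ because $z\nu>1$. Since $\beta+\delta=1-\delta$, Lemma \ref{Dual} and Theorem \ref{ThA} yield the pathwise bound
$$
\cI(g)^{1/2}\lesssim\Xi\,\ell^{1-H}(Y/\ell)^{1-\delta}.
$$
Define $p'$ by $\frac1{p'}=\frac1q+\frac{1-\delta}p$. Then $p'>p$, and by H\"older's inequality,
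$$
\|\cI(g)^{1/2}\|_{p'}\lesssim[g]_{\ell,q}\,\ell^{1-H}\big(\|Y\|_p/\ell\big)^{1-\delta}.
$$
The claim follows from \eqref{E2}, Lemma \ref{Self} and Lemma \ref{Cov}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}(ii)]
Let $t\in[1,T]$ and $L:=t^\nu$, and let $f$ be a component of $b'$. We refine \eqref{Hi} to
\begin{align}\label{LP}
f=\div g^{\rm hi}+\sum_{\ell\leq L}\div g^\ell+f^{\rm lo},\qquad g^\ell:=\nabla\Delta^{-1}\1_{\{1/(2\ell)<|D|\leq1/\ell\}}f,
\end{align}
where $\ell$ is dyadic and $f^{\rm lo}$ has frequencies in $\{|\xi|\leq1/L\}$. The fields $g^\ell$ are smooth and admissible. By \eqref{Up},
$$
[g^\ell]_{\ell,q}\lesssim\ell^H,\qquad\|f^{\rm lo}(0)\|_p\lesssim L^{H-1}.
$$
We apply \eqref{Ito} to the first term of \eqref{LP}, \eqref{Kry} to the sum, and Lemma \ref{Rev} to the last term. This gives
$$
\left\|\int_0^tf_\eps(X_s)\dif s\right\|_p\lesssim\sqrt t+\sum_{\ell\leq L}\ell^\delta(\Lambda L)^{1-\delta}+tL^{H-1}\lesssim\Lambda^{1-\delta}L,
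$$
where $tL^{H-1}\leq L$ because $\nu\geq\nu_H$. The same bound holds for the components of $b''$, and $\|W_t\|_p\lesssim L$. Thus $\|X_t\|_p\lesssim\Lambda^{1-\delta}t^\nu$ for all $t\in[1,T]$, which means that
$$
\Lambda\leq C\Lambda^{1-\delta}.
$$
Hence $\Lambda\leq C^{1/\delta}$, independently of $T$ and $\eps$. The theorem follows from \eqref{Trunc}.
\end{proof}

\section{High dimensions: Proof of Theorem \ref{Th1}}

We now assume \eqref{DIM} and take $\nu=\nu_H$ in the previous section. Then \eqref{Kry} holds for all $t\geq1$ and all large $p$, with $\Lambda$ replaced by $1$. We write $L:=t^{\nu_H}$, so that $t=L^{2-H}$. The same estimate shows that the particle is unlikely to be trapped.

\begin{lemma}\label{Ball}
For every $n\in\mN$ and all $t,r\geq1$,
$$
\mP(R_t\leq r)\lesssim(r/L)^n.
$$
\end{lemma}
\begin{proof}
We may assume that $\ell:=4r\leq L$. Let $U$ be uniform on $[-\pi,\pi]$ and independent of everything else. The field $g(x):=\ell\sin(x_1/\ell+U)e_1$ is admissible, and $[g]_{\ell,q}\leq\ell$. By \eqref{Kry}, the integral $F:=\int_0^t\div g_\eps(X_s)\dif s$ satisfies
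$$
\|F\|_p\lesssim\ell^{1-H}L=t(\ell/L)^{1-H}.
$$
If $R_t\leq r$ and $|U|\leq\frac12$, then $\div g\geq\cos1>\frac12$ on $\Gamma^1$, so that $F\geq t/2$. Since $U$ is independent of $X$,
$$
\mP(R_t\leq r)\leq2\pi\,\mP(F\geq t/2)\lesssim(\ell/L)^{(1-H)p}.
$$
It remains to take $p$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
(i) The upper bound is Theorem \ref{Th2}(ii). Inserting it in Lemma \ref{CR} gives $\|X_t\|_2\gtrsim tL^{H-1}=L$. This proves the lower bound for $p\geq2$. For $p<2$, H\"older's inequality gives $\theta\in(0,1)$ with $\|X_t\|_2\leq\|X_t\|_p^\theta\|X_t\|_4^{1-\theta}$. Since $\|X_t\|_4\lesssim L$, we get $\|X_t\|_p\gtrsim L$.

(ii) For both choices of $Z_t$, the bound on $\mP(Z_t>AL)$ follows from (i) and the inequalities of Jensen and Markov. Lemma \ref{Ball} bounds $\mP(R_t<L/A)$. If $\mE[R_t^2\,|\,b]<r^2$, then $\mP(R_t\leq2r\,|\,b)\geq\frac34$. Therefore
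$$
\mP\big(\mE[R_t^2\,|\,b]<(L/A)^2\big)\leq\tfrac43\,\mP(R_t\leq2L/A)\lesssim A^{-n}.
$$
Finally, take $t=2^k$ and $A=t^\eta$ with $\eta>0$ small. The Borel--Cantelli lemma and the monotonicity of $Z_t$ in $t$ give the almost sure limit.
\end{proof}

\section{Application to vanishing noise: Proof of Theorem \ref{Th3}}

We keep $\nu=\nu_H$ and the exponent $\delta$ of Section 5, which does not depend on $p$. Since $1-\delta>\beta>z/2>1-H/2$, we have
\begin{align}\label{Del}
\delta<H/2,\qquad\nu_H(1-\delta)>1/2.
\end{align}

\begin{proof}[Proof of Theorem \ref{Th3}]
{\bf (Step 1).} We prove \eqref{Kry0} for $\kappa=1$. We may take $p$ large. Put $L:=t^{\nu_H}$, and let $f$ be a component of $b'-b'*\phi_r$. The multiplier that maps $b'$ to $b'-b'*\phi_r$ is bounded by $2\min\{1,r|\xi|\}$.

Suppose first that $r\leq1$. By \eqref{Up}, the field $g:=\nabla\Delta^{-1}f$ satisfies $\|g(0)\|_{2p}\lesssim r^H$. So \eqref{Ito} gives
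$$
\left\|\int_0^tf_\eps(X_s)\dif s\right\|_p\lesssim r^H\sqrt t\leq r^\delta L^{1-\delta}.
$$
For $t\geq1$, the last inequality follows from \eqref{Del}. For $t\leq1$, it follows from $r\leq L$, $\delta<H$ and $\sqrt t\leq L^{1-H}$.

If $1\leq r\leq L$, we decompose $f$ as in \eqref{LP}. Now $[g^\ell]_{\ell,q}\lesssim\ell^H\min\{1,r/\ell\}$ and $\|f^{\rm lo}(0)\|_p\lesssim rL^{H-2}$. By \eqref{Ito}, \eqref{Kry} and \eqref{Del},
$$
\left\|\int_0^tf_\eps(X_s)\dif s\right\|_p\lesssim\sqrt t+\sum_{\ell\leq L}\min\{1,r/\ell\}\,\ell^\delta L^{1-\delta}+r\lesssim r^\delta L^{1-\delta}.
$$
The same bounds hold for $b''$, which proves \eqref{Kry0}.

{\bf (Step 2).} For general $\kappa$, put $\lambda:=\kappa^{1/H}$. The process $\lambda^{-1}X^{\kappa,\eps}_{\lambda^{2-H}t}$ solves \eqref{SDE} with the field $b^\lambda$ and the mollification parameter $\eps/\lambda\leq1$. The field $b^\lambda$ satisfies {\bf (H)} with the same $\Theta$. Since \eqref{Kry0} is invariant under this rescaling, (i) follows.

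In the same way, Theorem \ref{Th1} and \eqref{Short} give
\begin{align}\label{Resc}
\|X^{\kappa,\eps}_t\|_p\lesssim t^{\nu_H}+\sqrt{\kappa t}\quad(t>0),\qquad\|X^{\kappa,\eps}_t\|_p\gtrsim t^{\nu_H}\quad(t\geq\lambda^{2-H}).
\end{align}

{\bf (Step 3).} By \eqref{Resc}, the stationarity of the increments and Kolmogorov's criterion, the laws of $(b,X^{\kappa,\eps},W)$ are tight in $\bH^{-1}_{\rm loc}\times C(\mR_+;\mR^d)^2$. We rewrite \eqref{Kry0} as
$$
\left\|X^{\kappa,\eps}_t-\sqrt{2\kappa}\,W_t-\int_0^t(b_\eps*\phi_r)(X^{\kappa,\eps}_s)\dif s\right\|_p\lesssim r^\delta t^{\nu_H(1-\delta)}.
$$
For fixed $r$, the map $(b,\eps)\mapsto b_\eps*\phi_r$ is continuous on $\bH^{-1}_{\rm loc}\times[0,1]$ for locally uniform convergence, where $b_0:=b$. By Fatou's lemma, every limit point satisfies the same inequality with $(\kappa_0,0)$ in place of $(\kappa,\eps)$. Letting $r\to0$ gives the equation in (ii).

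Finally, \eqref{Resc} holds for every $p$, so all moments converge. If $\kappa_0=0$, this yields $\|X_t\|_p\asymp t^{\nu_H}$ for all $t>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABK24} S. Armstrong, A. Bou-Rabee and T. Kuusi: Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115.

\bibitem{ABK26} S. Armstrong, A. Bou-Rabee and T. Kuusi: Superdiffusion and anomalous regularization in self-similar random incompressible flows. arXiv:2601.22142.

\bibitem{AM} M. Avellaneda and A. J. Majda: Mathematical models with exact renormalization for turbulent transport. {\it Comm. Math. Phys.} {\bf 131} (1990), 381--429.

\bibitem{BQS} M. Bal\'azs, J. Quastel and T. Sepp\"al\"ainen: Fluctuation exponent of the KPZ/stochastic Burgers equation. {\it J. Amer. Math. Soc.} {\bf 24} (2011), 683--708.

\bibitem{BCGL} J.-P. Bouchaud, A. Comtet, A. Georges and P. Le Doussal: Anomalous diffusion in random media of any dimensionality. {\it J. Physique} {\bf 48} (1987), 1445--1450.

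\bibitem{BG} J.-P. Bouchaud and A. Georges: Anomalous diffusion in disordered media: statistical mechanisms, models and physical applications. {\it Phys. Rep.} {\bf 195} (1990), 127--293.

\bibitem{CHT} G. Cannizzaro, L. Haunschmid-Sibitz and F. Toninelli: $\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl of the 2D GFF. {\it Ann. Probab.} {\bf 50} (2022), 2475--2498.

\bibitem{CMOW} G. Chatzigeorgiou, P. Morfe, F. Otto and L. Wang: The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off. arXiv:2212.14244.

\bibitem{DKL} V. H. de la Pe\~na, M. J. Klass and T. L. Lai: Self-normalized processes: exponential inequalities, moment bounds and iterated logarithm laws. {\it Ann. Probab.} {\bf 32} (2004), 1902--1933.

\bibitem{Fa} A. Fannjiang: Phase diagram for turbulent transport: sampling drift, eddy diffusivity and variational principles. {\it Physica D} {\bf 136} (2000), 145--174.

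\bibitem{GP} L. Gr\"afner and N. Perkowski: Weak well-posedness of energy solutions to singular SDEs with supercritical distributional drift. arXiv:2407.09046.

\bibitem{Gu} W. Gustin: Boxing inequalities. {\it J. Math. Mech.} {\bf 9} (1960), 229--239.

\bibitem{HZ} Z. Hao and X. Zhang: SDEs with supercritical distributional drifts. arXiv:2312.11145.

\bibitem{HK} J. Honkonen and E. Karjalainen: Diffusion in a random medium with long-range correlations. {\it J. Phys. A} {\bf 21} (1988), 4217--4234.

\bibitem{KLO} T. Komorowski, C. Landim and S. Olla: {\it Fluctuations in Markov Processes}. Springer, 2012.

\bibitem{KO} T. Komorowski and S. Olla: On the superdiffusive behavior of passive tracer with a Gaussian drift. {\it J. Stat. Phys.} {\bf 108} (2002), 647--668.

\bibitem{LS} R. S. Liptser and A. N. Shiryaev: {\it Statistics of Random Processes II}. Second edition, Springer, 2001.

\bibitem{LZ} T. J. Lyons and W. Zheng: A crossing estimate for the canonical process on a Dirichlet space and a tightness result. {\it Ast\'erisque} {\bf 157--158} (1988), 249--271.

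\bibitem{PS} S. C. Port and C. J. Stone: Random measures and their application to motion in an incompressible fluid. {\it J. Appl. Probab.} {\bf 13} (1976), 498--506.

\bibitem{TV} B. T\'oth and B. Valk\'o: Superdiffusive bounds on self-repellent Brownian polymers and diffusion in the curl of the Gaussian free field in $d=2$. {\it J. Stat. Phys.} {\bf 147} (2012), 113--131.

\end{thebibliography}

\end{document}
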